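\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ox}{\otimes}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\rk}{rk}
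\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title[Degree independence in the Grothendieck ring]
{Degree independence of the moduli spaces of Higgs bundles in the
Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14H60. Secondary: 14D20, 14C15.}
\keywords{Higgs bundle, holomorphic chain, stable pair, flip,
Grothendieck ring.}

\begin{document}

\begin{abstract}
We study the moduli spaces of stable Higgs bundles of rank $n$ and coprime
degree $d$ on a complex curve of genus at least two, with fixed or with
varying determinant. We prove that their classes in the Grothendieck ring of
varieties do not depend on $d$. No element of the ring is inverted and no
completion is taken. The proof combines flips of moduli spaces of chains with
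a section and the monodromy of abelian covers of the generic curve. As a
consequence, the stable birational types of the components of the nilpotent
cone do not depend on $d$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth connected complex projective curve $X$ of genus $g\geq2$, with
canonical bundle $K$. A Higgs bundle is a vector bundle $V$ on $X$ together
with a map $\Phi\colon V\to V\ox K$. For coprime $n$ and $d$, the stable Higgs
bundles of rank $n$ and degree $d$ form a smooth quasi-projective variety
$\cM(n,d)$. Fixing $\det V$ and asking $\Phi$ to be traceless gives a smooth
subvariety $\check\cM(n,d)$, the moduli space for $\SL_n$. The group $\CC^*$
acts on both by scaling $\Phi$. We write $\cF(n,d)$ and $\check\cF(n,d)$ for
the fixed loci, which are smooth and projective.

Hausel and Thaddeus observed that the Betti numbers of $\cM(n,d)$ and
$\check\cM(n,d)$ do not depend on $d$, because the corresponding character
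varieties are Galois conjugate \cite{HT,Ha}. This argument does not see the
algebraic structure. The fixed loci do not match component by component
either. One component is the moduli space of stable bundles, whose Betti
numbers do depend on $d$ \cite{HN}.

The independence of the Hodge numbers, conjectured in \cite{Ha}, was proved by
Groechenig, Wyss and Ziegler \cite{GWZ}. For $\GL_n$ see also Mellit \cite{Me}
and Yu \cite{Yu}. Loeser and Wyss \cite{LW}, and Hoskins and Pepin Lehalleur
\cite{HPL}, obtained versions for Chow motives with coefficients in a field of
characteristic zero.

The finest additive invariant of a variety is its class in the Grothendieck
ring $K_0(\Var_\CC)$, and for this class the question has remained open. The
algorithm of \cite{GHS,GH} and the formula of Fedorov, Soibelman and Soibelman
\cite{FSS} compute $[\cM(n,d)]$ after inverting the class $\LL$ of the affine
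line and completing. Together with \cite{Me}, this gives degree independence
for $\GL_n$ in the completed ring. But $\LL$ is a zero divisor \cite{Bo}, and
inverting it loses the relation with stable birational geometry \cite{LL}. For
$\SL_n$ we know of no proof even in the completed ring. Our main results are
the following.

\begin{theorem}\label{thm:main-1}
Let $d$ and $d'$ be coprime to $n$. Then
$$
[\cM(n,d)]=[\cM(n,d')]\qquad\text{and}\qquad
[\check\cM(n,d)]=[\check\cM(n,d')]
$$
in $K_0(\Var_\CC)$. Moreover, $[\cF(n,d)]=[\cF(n,d')]$ and
$[\check\cF(n,d)]=[\check\cF(n,d')]$.
\end{theorem}

\begin{theorem}\label{thm:main-2}
There is a polynomial $Q_{g,n}$ with integer coefficients such that, for every
curve $X$ of genus $g$ and every $d$ coprime to $n$,
$$
[\cM(n,d)]=Q_{g,n}\big(\LL,[\Jac\,X],[X],[\Sym^2X],\dots,[\Sym^{g-1}X]\big)
$$
in $K_0(\Var_\CC)$.
\end{theorem}

The next statement is obtained by setting $\LL=0$, so it needs the unlocalized
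ring. Recall that the nilpotent cone is the locus where $\Phi$ is nilpotent.

\begin{corollary}\label{cor:cone}
For $d,d'$ coprime to $n$, there is a bijection between the irreducible
components of the nilpotent cones of $\check\cM(n,d)$ and $\check\cM(n,d')$
under which corresponding components are stably birational. The same holds for
$\cM(n,d)$ and $\cM(n,d')$.
\end{corollary}

The proof has two parts. In Sections \ref{sec:chains}--\ref{sec:general} we
show that the classes of the fixed loci lie in an explicit subgroup of the
Grothendieck ring. The fixed loci are moduli spaces of chains, and we vary
their stability parameter as Garc\'{\i}a-Prada and Heinloth do in \cite{GH}.
To avoid stacks, whose classes have denominators, we equip the chains with a
section, as Thaddeus did for bundles of rank $2$ \cite{Th}. Mu\~noz
\cite[Section 4]{Mu} described the flip loci of triples when the
Jordan--H\"older filtration has length at most three, and Mozgovoy and Reineke
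\cite{MR} treated pairs of any rank using stacks. We describe the flip loci
for any length by means of framed spaces, analogous to the smooth models of
Engel and Reineke \cite{ER}.

In Sections \ref{sec:monodromy} and \ref{sec:higgs} we show that, for the
generic curve, a class in this subgroup is determined by its monodromy. This
rests on the Prym representations studied by Looijenga \cite{Lo}. Galois
conjugation preserves monodromy, so the theorems follow for the generic curve.
They follow for all curves by specialization.

\section{Grothendieck rings}\label{sec:rings}

All fields have characteristic zero. An algebraic space of finite type is
stratified by varieties, so it has a class in the Grothendieck ring. We use
the following facts. Here $T$ is a variety over a field $k$.
\begin{enumerate}
\item If a morphism $Y\to Y'$ over $T$ is bijective on geometric points, then
$[Y]=[Y']$ in $K_0(\Var/T)$.
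\item Let $Y\to S\times T$ be a morphism and $c\in K_0(\Var/T)$. If
$[Y_s]=c_{k(s)}$ in $K_0(\Var/T_{k(s)})$ for all points $s\in S$, closed or
not, then $[Y]=[S]\boxtimes c$. This follows by spreading out and noetherian
induction.
\item If the positive integers $N_i$ have greatest common divisor $1$, the
classes $[\PP^{N_i-1}]$ generate the unit ideal of $\ZZ[\LL]$. Indeed,
$[\PP^{N+N'-1}]=[\PP^{N-1}]+\LL^N[\PP^{N'-1}]$, so Euclid's algorithm applies.
\item Let $k$ be the field of complex Puiseux series. There is a ring
homomorphism $K_0(\Var_k)\to K_0(\Var_\CC)$ which sends $[\mathcal Y_k]$ to
the class of the special fibre, for every smooth proper scheme $\mathcal Y$
over $\CC[[t]]$ \cite[Section 3]{NS}.
\item The group $K_0(\Var_\CC)/(\LL)$ is free on the stable birational classes
of smooth connected projective varieties \cite{LL}.
\end{enumerate}

Until the end of Section \ref{sec:general}, the curve $X$ is defined over any
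algebraically closed field $\Bbbk$, and has a base point $x_0$. To keep track
of determinants we work in $K_0(\Var/\Jac\,X)$. This is a commutative algebra
over $K_0(\Var_\Bbbk)$, with product induced by the group law. For $m,j\geq0$
and $e\in\ZZ$, put
\begin{align*}
J_m&=[\Jac\,X\to\Jac\,X,\ M\mapsto M^m],\\
S_{j,e}&=[\Sym^jX\to\Jac\,X,\ D\mapsto\cO(D-jx_0)^e].
\end{align*}

\begin{definition}
Let $R$ be the subring generated by $\LL$ and all the $J_m$ and $S_{j,e}$. For
$n\geq1$, let $R_n\subset R$ be the ideal generated by the $J_m$ with
$m\mid n$.
\end{definition}

\begin{lemma}\label{lem:R}
\begin{enumerate}
\item[(i)] $J_mJ_{m'}=[\Jac\,X]\,J_{\gcd(m,m')}$. In particular
$R_nR_{n'}\subset R_{n+n'}$.
\item[(ii)] The inversion of $\Jac\,X$ preserves $R_n$. Over any extension $k$
of $\Bbbk$, the elements of $R_n$ are invariant under translation by $M^n$,
for $M\in(\Jac\,X)(k)$.
\item[(iii)] $J_mS_{j,e}$ depends only on $e$ modulo $m$.
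\item[(iv)] Set $S_{j,e}=0$ for $j<0$ and $\PP^{-1}=\emptyset$. For
$j\geq g-1$,
$$
S_{j,e}=[\PP^{j-g}]\,J_{|e|}+\LL^{j-g+1}\,\tau\,S_{2g-2-j,-e},
$$
where $\tau$ is the class of a point of $\Jac\,X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), change coordinates on $(\Jac\,X)^2$ by a matrix in $\GL_2(\ZZ)$.
Inversion fixes $J_m$ and sends $S_{j,e}$ to $S_{j,-e}$. The rest of (ii), and
(iii), follow by translating the source of $J_m$. For a line bundle $M$ of
degree $j$, Riemann--Roch gives
$$
[\PP H^0(M)]=[\PP^{j-g}]+\LL^{j-g+1}[\PP H^0(K\ox M^{-1})].
$$
Stratify the Jacobian by $h^0$ and use a Poincar\'e bundle. This gives (iv)
for $e=1$, and the general case follows by pushing forward along
$M\mapsto M^e$.
\end{proof}

\section{Moduli spaces of chains and pairs}\label{sec:chains}

\subsection{Chains and pairs}

A \emph{chain} is a diagram $E=(E_0\to E_1\to\dots\to E_r)$ of vector bundles
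on $X$, some of which may be zero. Its \emph{type} is $v=(n_j,d_j)_j$, where
$n_j=\rk E_j$ and $d_j=\deg E_j$. We set $\rk v=\sum n_j$. Every space of
chains below is mapped to $\Jac\,X$ by
$$
E\longmapsto\bigotimes_j\,(\det E_j)(-d_jx_0),
$$
and its class is taken in $K_0(\Var/\Jac\,X)$. This map is additive in exact
sequences.

A \emph{Hecke chain} is a chain whose maps are all generically isomorphisms.
We treat two cases at once. In the \emph{general case} the objects are all
chains, and a subobject is a subchain made of subbundles. In the \emph{Hecke
case}, objects and subobjects are also required to be Hecke chains. Subobjects
then correspond to subspaces of the common generic fibre.

For $a\in\RR^{r+1}$ put
$$
\theta_a(E)=\theta_a(v)=\sum_j(d_j+a_jn_j).
$$
In the general case, $a$ is \emph{admissible} if $a_{j-1}-a_j>2g-2$ for all
$j$. In the Hecke case every $a$ is admissible. We write $\one=(1,\dots,1)$.

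\begin{definition}
The category $\cA_a$ consists of the objects $E$ with $\theta_a(E)=0$ and
$\theta_a(E')\leq0$ for all subobjects $E'$. We denote by $\Omega_a(v)$ the
set of types $u$ such that both $u$ and $v-u$ are types of objects of $\cA_a$.
\end{definition}

As usual, $\cA_a$ is an abelian category of finite length. If the type of an
object lies in $\Omega_a(v)$, so do the types of its subquotients in $\cA_a$.
Dualizing and reversing a chain is an anti-equivalence from $\cA_a$ to
$\cA_{a^*}$, where $a_j^*=-a_{r-j}$. If $a$ is admissible, so is $a^*$.

\begin{definition}
Fix a vertex $i$ and an integer $q$. A \emph{pair} $(E,s)$ is an object $E$
with a section $s\in H^0(E_i(qx_0))$. It is \emph{$a$-semistable} if
\begin{align*}
\theta_a(E')&\leq0\quad\text{for all subobjects $E'\neq0$},\\
\theta_a(E/E')&\geq0\quad\text{for all subobjects $E'\neq E$ containing $s$}.
\end{align*}
It is \emph{$a$-stable} if all these inequalities are strict.
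\end{definition}

A non-zero stable pair has $\theta_a(E)<0$ and $s\neq0$. If $(G,s)$ is stable
and $F\in\cA_a$, comparing $\theta_a$ on the image and the coimage of a map
shows that
\begin{equation}\label{eqn:hom}
\Hom(F,G)=0,\qquad\{f\in\Hom(G,F)\mid f(s)=0\}=0.
\end{equation}
In the same way an endomorphism of $G$ which kills $s$ is zero. So stable
pairs have no automorphisms.

\begin{lemma}\label{lem:bounded}
The objects $E$ of type $v$ with $\theta_a(E')\leq0$ for all subobjects form a
bounded family. In particular $\Omega_a(v)$ is finite.
\end{lemma}

\begin{proof}
Let $V\subset E_j$ be the maximal destabilizing subbundle. Its non-zero images
in $E_{j+1},\dots,E_r$ have slope at least $\mu(V)$. Applying the hypothesis
to the subobject they generate gives $\mu(V)\leq\max_l(-a_l)$. This bounds
$E_j$ in the general case. In the Hecke case the argument applies to $j=0$,
and each $E_j/E_0$ has fixed length.
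\end{proof}

Stability and semistability are open conditions, by properness of Quot
schemes. Hence the $a$-stable pairs of type $v$ form an algebraic space of
finite type, which we denote by $\cN_a(v)$. It depends only on the position of
$a$ relative to the hyperplanes
\begin{equation}\label{eqn:walls}
d'+\sum_ja_jn_j'=0,\qquad d'\in\ZZ,\quad 0\leq n_j'\leq n_j,\quad (n'_j)\neq0.
\end{equation}
These form a locally finite family. We call their points \emph{critical
values}.

\subsection{Extensions}

For chains $F$ and $G$, let $\Ext^p(G,F)$ be the hypercohomology of the
two-term complex
\begin{equation}\label{eqn:complex}
\bigoplus_jG_j^*\ox F_j\longrightarrow\bigoplus_jG_{j-1}^*\ox F_j .
\end{equation}
For a pair $P=(G,s)$, let $\Ext^p(P,F)$ be the hypercohomology of
\begin{equation}\label{eqn:complex2}
\bigoplus_jG_j^*\ox F_j\longrightarrow
\Big(\bigoplus_jG_{j-1}^*\ox F_j\Big)\oplus F_i(qx_0),
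\end{equation}
where the last component is evaluation at $s$. By \cite{GK}, $\Ext^0$ is the
space of homomorphisms (killing $s$, in the second case), and $\Ext^1$
classifies extensions $0\to F\to E\to G\to0$ (with a lift of $s$, in the
second case). The Euler characteristic $\chi(G,F)$ of \eqref{eqn:complex}
depends only on the types. The first part of the next lemma is known
\cite{AGS}.

\begin{lemma}\label{lem:ext2}
\begin{enumerate}
\item[(i)] In the general case, let $a$ be admissible and $F,G\in\cA_a$. Then
$\Ext^2(G,F)=0$. If $H^1(F_i(qx_0))=0$, then also $\Ext^2((G,s),F)=0$ for
every $s$.
\item[(ii)] If $F$ and $G$ are Hecke chains, then $\Ext^2(G,F)=0$, and
$\Ext^2((G,s),F)=0$ for every $s\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Serre duality, an element of $\Ext^2(G,F)^*$ is a collection of maps
$\psi_j\colon F_j\to G_{j-1}\ox K$ commuting with the arrows, where
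$\psi_0=\psi_{r+1}=0$. Let $I_j$ be the image of $\psi_j$. The $I_j$ form a
quotient of $F$, and the $I_j\ox K^{-1}$ form a chain of subsheaves of $G$.
Therefore
$$
\sum_j\big(\deg I_j+(a_{j-1}-2g+2)\rk I_j\big)\leq0\leq
\sum_j(\deg I_j+a_j\rk I_j).
$$
Admissibility forces all $I_j=0$. The second assertion follows from the exact
sequence $H^1(F_i(qx_0))\to\Ext^2((G,s),F)\to\Ext^2(G,F)$.

(ii) The differentials of \eqref{eqn:complex} and \eqref{eqn:complex2} are
generically surjective, so they are surjective on $H^1$.
\end{proof}

\section{Framed spaces and flip loci}\label{sec:flips}

Fix an admissible $a$, a set $\Omega=\Omega_a(v)$ and an extension $k$ of
$\Bbbk$. A \emph{framing} $W$ over $k$ assigns a vector bundle $W(E)$ on $S$
to each family $E$ of objects of $\cA_a$, with type in $\Omega$, over a
$k$-scheme $S$. We require $W$ to be an exact $\cO_S$-linear functor,
compatible with base change, whose rank $N(u)$ is a linear function of the
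type. The basic example, for $q$ large, is
$$
W_{i,q}(E)=H^0(E_i(qx_0)).
$$

By exactness, for $s\in W(E)$ there is a smallest subobject
$\langle s\rangle\subset E$ in $\cA_a$ with $s\in W(\langle s\rangle)$. We say
that $s$ \emph{generates} $E$ if $\langle s\rangle=E$. This is an open
condition. If $s$ generates, a map out of $E$ in $\cA_a$ which kills $s$ is
zero. So for $u\in\Omega$, the objects of type $u$ with a generator form an
algebraic space of finite type $\Fr_a(W,u)$. The definitions give
\begin{equation}\label{eqn:small}
\Fr_a(W_{i,q},u)=\cN_{a-\epsilon\one}(u)
\end{equation}
for $\epsilon>0$ small.

\begin{lemma}\label{lem:additive}
Let $0\to W'\to W\to W''\to0$ be an exact sequence of framings, and let $N'$
be the rank of $W'$. Then
$$
[\Fr_a(W,u)]=\sum_{u'+u''=u}\LL^{N'(u')-\chi(u'',u')}\,
[\Fr_a(W'',u')]\,[\Fr_a(W',u'')].
$$
The sum is over $u',u''\in\Omega$, omitting the terms with negative exponent.
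The formula also holds with $W'$ and $W''$ exchanged.
\end{lemma}

\begin{proof}
Let $s\in W(E)$ have image $t\in W''(E)$. Put $E'=\langle t\rangle$ and
$F=E/E'$. The image $\bar s$ of $s$ in $W(F)$ lies in $W'(F)$. Since
$\langle s\rangle\supset E'$, the element $s$ generates $E$ if and only if
$\bar s$ generates $F$. By (1) and (2) of Section \ref{sec:rings}, it is
enough to fix $(E',t)$ and $(F,\bar s)$ over a field, and to show that the
possible $(E,s)$ form an affine space of the stated dimension.

Choose a lift $\tilde t\in W(E')$ of $t$. Giving $s$ amounts to giving the
lift $s-\tilde t\in W'(E)$ of $\bar s$. Over the affine space $\Ext^1(F,E')$
these lifts form a trivial torsor under $W'(E')$. The automorphism of an
extension defined by $f\in\Hom(F,E')$ translates the lift by $W'(f)(\bar s)$.
The map $f\mapsto W'(f)(\bar s)$ is injective because $\bar s$ generates. The
quotient is therefore
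$$
\Ext^1(F,E')\times\big(W'(E')/\Hom(F,E')\big).
$$
By Lemma \ref{lem:ext2} its dimension is $N'(u')-\chi(u'',u')$. In particular
this number is non-negative whenever both factors are non-empty.

The formula shows that $W$ and $W'\oplus W''$ give the same classes. This
proves the last assertion.
\end{proof}

For a non-zero type $u$, set $I(u)=R_{\rk u}$ in the general case and
$I(u)=R_{r+1}$ in the Hecke case. In both cases $I(u)\subset R_{\rk u}$ and
$I(u)I(u')\subset I(u+u')$. We shall prove the following statement by
induction on $\rk u$.
\begin{itemize}
\item[$(*)_u$] For every admissible $a$ with $\theta_a(u)=0$ and every vertex
$i$, we have $[\Fr_a(W_{i,q},u)]\in I(u)$ for all sufficiently large $q$.
\end{itemize}

\begin{proposition}\label{prop:flip}
Let $a$ be admissible with $\theta_a(v)<0$, and assume $(*)_u$ for
$0<\rk u<\rk v$. Consider the decompositions $v=v'+u$ for which $\cN_a(v')$ is
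non-empty and $u\neq0$ is the type of an object of $\cA_a$. Assume that for
each of them
$$
\Ext^2(P,F)=\Ext^2(F,G)=0
$$
whenever $P=(G,s)\in\cN_a(v')$ and $F\in\cA_a$ has type in $\Omega_a(u)$.

Let $a^\pm=a\pm\epsilon c$, where $c\in\RR_{>0}^{r+1}$ and $\epsilon>0$ is
small. Then
$$
[\cN_{a^\pm}(v)]=[\cN_a(v)]+\sum_{v=v'+u}[\cN_a(v')]\,z_u^\pm,
\qquad z_u^\pm\in I(u).
$$
\end{proposition}

\begin{proof}
The sum is finite by Lemma \ref{lem:bounded}. Since
$\theta_a(v')=\theta_a(v)<0$, both $v'$ and $u$ have rank less than $\rk v$.
We first describe the two flip loci, and then compute their classes.

\smallskip\noindent\emph{The side $a^-$.}
A pair $(E,s)$ is $a^-$-stable if and only if it is $a$-semistable and no
subobject $E'\neq E$ containing $s$ has $\theta_a(E/E')=0$. The subobjects
with $\theta_a=0$ are closed under sums, so there is a largest one,
$F\in\cA_a$. The quotient pair $P=(E/F,\bar s)$ is $a$-stable. Thus $(E,s)$
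determines $P$, $F$ and a class $\xi\in\Ext^1(P,F)$. By \eqref{eqn:hom} and
the hypothesis, $W_P=\Ext^1(P,-)$ is a framing.

Conversely, the pair $(E,s)$ defined by any such $(P,F,\xi)$ is
$a$-semistable, and $F$ is its largest subobject with $\theta_a=0$. We claim
that it is $a^-$-stable exactly when $\xi$ generates $F$. Suppose that $E'$
contains $s$ and that $Q=E/E'\neq0$ has $\theta_a(Q)=0$. Then $Q\in\cA_a$. The
cokernel of $F\to Q$ receives a surjection from $E/F$ which kills $\bar s$, so
it vanishes by \eqref{eqn:hom}. Hence $Q=F/F'$, and the map $E\to Q$ splits
the image of $\xi$ in $W_P(F/F')$. This means that $\xi\in W_P(F')$. In the
other direction, if $\xi\in W_P(F')$ with $F'\neq F$, the splitting produces
such a quotient $Q$.

So the part of $\cN_{a^-}(v)$ where $F$ has type $u$ is, up to a bijective
morphism, a space over $\cN_a(v')$ with fibres $\Fr_a(W_P,u)$.

\smallskip\noindent\emph{The side $a^+$.}
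A pair is $a^+$-stable if and only if it is $a$-semistable and has no non-zero
subobject with $\theta_a=0$. There is a smallest subobject $G$ containing $s$
with $\theta_a(E/G)=0$. Then $P=(G,s)$ is $a$-stable and $F=E/G\in\cA_a$.

Conversely, let $E$ be defined by $\xi\in\Ext^1(F,G)$. A subobject of $E$ with
$\theta_a=0$ maps injectively to $F$, by \eqref{eqn:hom}, and it splits $\xi$
over its image. So $(E,s)$ is $a^+$-stable exactly when $\xi$ does not come
from a proper quotient of $F$ in $\cA_a$. This says that $\xi$ generates
$F^*\in\cA_{a^*}$ for the framing $W_P(F^*)=\Ext^1(F,G)$. The fibres over
$\cN_a(v')$ are again framed spaces. Dualizing inverts the determinant, which
preserves the ideals $I(u)$.

\smallskip\noindent\emph{The classes of the fibres.}
Suppose that a framing is given for each point $P$ of $\cN_a(v')$, over the
residue field of $P$. Call this collection \emph{uniform} if its rank does not
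depend on $P$ and, for each non-zero type $w$ in its domain, the class of the
framed space of type $w$ is the base change of an element of $I(w)$ which does
not depend on $P$. By (2) of Section \ref{sec:rings}, it remains to show that
$W_P$ is uniform.

If two terms of a short exact sequence are uniform, so is the third. Indeed,
in Lemma \ref{lem:additive} the class $[\Fr_a(W',w)]$ has coefficient $1$. In
the formula with $W'$ and $W''$ exchanged, $[\Fr_a(W'',w)]$ has coefficient
$1$. So we can solve for any of the three classes by induction on $\rk w$,
without dividing by $\LL$.

We treat the side $a^-$. For the other, replace $F$ by $F^*$. The following
framings are uniform.
\begin{enumerate}
\item[(a)] $F\mapsto H^0(F_j\ox L)$, where the line bundle $L$ may depend on
$P$ but has a fixed large degree $l$. Write $L=M(lx_0)$. Tensoring by $M$
identifies the framed space of type $w$ with that of $W_{j,l}$, and translates
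the determinant by $M^{\rk w}$. Now apply $(*)_w$ and Lemma \ref{lem:R}(ii).
\item[(b)] $F\mapsto F_j|_{x_0}$, which is the cokernel of
$W_{j,l}\to W_{j,l+1}$.
\item[(c)] $F\mapsto H^0(F_j\ox V(lx_0))$, where $V$ moves with $P$ in a
bounded family of fixed rank $\rho\geq1$ and fixed degree, and $l$ is large.
Choose $l_1$ such that $V(l_1x_0)$ is always globally generated. The residue
field is infinite, so general sections give an exact sequence
$$
0\to\cO((l-l_1)x_0)^{\rho-1}\to V(lx_0)\to L\to0,
$$
with $L$ a line bundle of fixed degree at least $l-l_1$. Now apply (a).
\end{enumerate}

Each term $C$ of \eqref{eqn:complex2} is a sum of bundles $F_j\ox V$, with $V$
as in (c). For $l$ large, its cohomology is computed functorially by
$$
H^0(C(lx_0))\to H^0(C(lx_0)|_{lx_0}).
$$
The source is uniform by (c). The target is an iterated extension of framings
of the form (b). So $\Ext^\bullet(P,F)$ is the cohomology of a complex
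$W^0\to W^1\to W^2$ of uniform framings, which is exact at both ends. Hence
$Z=\ker(W^1\to W^2)$ is uniform, and so is $W_P=Z/W^0$.
\end{proof}

\section{Classes of the moduli spaces of Hecke chains}\label{sec:hecke}

In this section we are in the Hecke case. We write $p$ for the common rank of
the bundles $E_j$.

\begin{proposition}\label{prop:hecke}
For every non-zero type $v$ and all $a,i,q$, we have $[\cN_a(v)]\in R$. If
$p\geq2$, then $[\cN_a(v)]\in R_{r+1}$. Moreover $(*)_v$ holds.
\end{proposition}

\begin{proof}
We use induction on $p$. The space $\cN_a(v)$ is empty unless $\theta_a(v)<0$
and $d_0\leq\dots\leq d_r$, so we assume this.

For $p=1$, a pair is stable if and only if $s\neq0$. It is given by the
divisor $D$ of $s$ and the divisors of the $r$ arrows. So $[\cN_a(v)]$ is a
product of classes $S_{j,e}$, and the factor coming from $D$ is
$S_{d_i+q,\,r+1}$. For $q$ large this factor is a multiple of $J_{r+1}$, by
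Lemma \ref{lem:R}(iv). Now $(*)_v$ follows from \eqref{eqn:small}.

Let $p\geq2$. A section $s\neq0$ lies in a subobject $E'\neq E$ made of line
bundles, and $\deg E_i'\geq-q$. For $j<i$, the sheaf $E_i'/E_j'$ embeds in
$E_i/E_j$. Hence $\deg E_j'\geq-q-(d_r-d_0)$ for all $j$. It follows that
$\theta_{a-t\one}(E/E')<0$ for $t$ larger than a constant independent of the
pair. For such $t$, the space $\cN_{a-t\one}(v)$ is empty.

Apply Proposition \ref{prop:flip} at the finitely many critical values between
$a$ and $a-t\one$. Its hypotheses hold by induction and Lemma
\ref{lem:ext2}(ii). Each term $[\cN(v')]z_u^\pm$ lies in
$R\cdot R_{r+1}=R_{r+1}$. So $[\cN_a(v)]\in R_{r+1}$, and \eqref{eqn:small}
gives $(*)_v$.
\end{proof}

\section{Critical values for arbitrary chains}\label{sec:general}

We pass to the general case. Choose $\delta_0>\dots>\delta_r$ such that the
averages $\delta(I)$ over the intervals $I\subset\{0,\dots,r\}$ are pairwise
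distinct. Given a type $v$ and an admissible $a$ with $\theta_a(v)=0$, put
$$
\bar\delta=\frac{\sum_j\delta_jn_j}{\rk v},\qquad
a(t)=a+t(\delta-\bar\delta\,\one),\quad t\geq0.
$$
Every $a(t)$ is admissible, and $\theta_{a(t)}(v)=0$. The next lemma is a
variant of the reduction used in \cite{GH}.

\begin{lemma}\label{lem:ray}
Let $t$ be large. If $\cA_{a(t)}$ has objects of type $v$, then $n_j$ is
constant on an interval $I$ and zero outside it. In that case, these objects
are exactly the Hecke chains on $I$ of type $v$ which lie in the category
$\cA_a$ of the Hecke case. They have the same subobjects in the two
categories.
\end{lemma}

\begin{proof}
Let $E\in\cA_{a(t)}$ have type $v$. Its generic fibre is a representation of a
quiver of type $A$, so it is a direct sum of interval representations. Order
the isotypic summands by decreasing $\delta(I)$. The partial sums define a
filtration of $E$ whose quotients $G^I$ are Hecke chains on $I$. The steps of
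the filtration have $\theta_{a(t)}\leq0$, so summation by parts gives
$$
\sum_I\delta(I)\,\theta_{a(t)}(G^I)\leq0.
$$
Along $I$, the degrees of the $G_j^I$ do not decrease, while the $\delta_j$
decrease. Chebyshev's sum inequality yields
$$
\sum_I\delta(I)\sum_j\deg G_j^I\geq\sum_j\delta_jd_j.
$$
Since $\sum_I(\delta(I)-\bar\delta)\rk G^I=0$, we conclude that
$$
t\sum_I(\delta(I)-\bar\delta)^2\rk G^I\leq C,
$$
where $C$ depends only on $a$, $\delta$ and $v$. So for $t$ large only one
interval occurs.

On Hecke chains on this interval, $\theta_{a(t)}=\theta_a$. Hence $E$ lies in
the category $\cA_a$ of the Hecke case. Conversely, the objects of type $v$ in
that category are bounded, so $\theta_a$ is bounded above on their subchains.
A subchain which is not a Hecke chain has non-decreasing, non-constant ranks
$n_j'$ on $I$. Thus $\sum(\delta_j-\bar\delta)n_j'<0$, and its value of
$\theta_{a(t)}$ is negative for $t$ large.
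\end{proof}

\begin{proposition}\label{prop:general}
In the general case, $(*)_v$ holds for every non-zero type $v$.
\end{proposition}

\begin{proof}
We use induction on $n=\rk v$. By Lemma \ref{lem:ray} and Proposition
\ref{prop:hecke}, there is $t_1$ such that
$[\Fr_{a(t_1)}(W_{i,q},v)]\in R_n$ for $q$ large. (If $n_i=0$, this space is
empty.) As $[0,t_1]$ is compact, it is enough to prove the following: each
$t_0$ has a neighbourhood on which $[\Fr_{a(t)}(W_{i,q},v)]$ is constant
modulo $R_n$, for all large $q$.

Put $b_0=a(t_0)$ and $\Omega=\Omega_{b_0}(v)$. Take $q$ so large that
$H^1(F_i(qx_0))=0$ for all $F\in\cA_{b_0}$ with type in $\Omega$, and that the
conclusion of $(*)_u$ holds at $b_0$ for all $u\in\Omega\setminus\{0,v\}$. Let
$U$ be a ball of admissible parameters around $b_0$ which meets only those
hyperplanes \eqref{eqn:walls} that contain $b_0$. For $0\neq w\in\Omega$, put
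$U_w=\{b\in U\mid\theta_b(w)<0\}$. We claim that
\begin{equation}\label{eqn:claim}
[\cN_b(w)]\equiv[\Fr_{b_0}(W_{i,q},w)]\pmod{R_{\rk w}}
\qquad\text{for all $b\in U_w$}.
\end{equation}

We prove this by induction on $\rk w$. Consider a decomposition $w=w'+u$ as in
Proposition \ref{prop:flip}, at a point $b\in U_w$. By the choice of $U$, we
have $\theta_{b_0}(u)=\theta_{b_0}(w')=0$, and the chains $F$ and $G$ of that
proposition lie in $\cA_{b_0}$ and have types in $\Omega$. So Lemma
\ref{lem:ext2}(i) gives the required vanishing. We have $b\in U_{w'}$, so
$[\cN_b(w')]\in R_{\rk w'}$ by the two induction hypotheses. Hence
$$
[\cN_b(w')]\,z_u^\pm\in R_{\rk w'}R_{\rk u}\subset R_{\rk w}.
$$
Thus $[\cN_b(w)]$ is constant modulo $R_{\rk w}$ along every segment in $U_w$
with direction in $\pm\RR_{>0}^{r+1}$. Since $U_w$ is open and connected, any
two of its points are joined by a sequence of such segments. Taking
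$b_0-\epsilon\one$ as one of the points, \eqref{eqn:claim} follows from
\eqref{eqn:small}.

For $a(t)\in U$ we have $a(t)-\epsilon\one\in U_v$. So \eqref{eqn:claim} for
$w=v$, together with \eqref{eqn:small}, gives the local constancy.
\end{proof}

We now return to Higgs bundles. Let $A\subset K_0(\Var_\Bbbk)$ be the subring
generated by $\LL$, $[\Jac\,X]$ and the $[\Sym^jX]$ with $j\leq g-1$. By Lemma
\ref{lem:R}(iv), it contains the classes of all the symmetric products. For
$m\geq1$, $\mathbf j=(j_1,\dots,j_s)$ and $\mathbf e=(e_1,\dots,e_s)$, put
$$
Y(m;\mathbf j,\mathbf e)=\Big\{(M,D_1,\dots,D_s)\ \Big|\
M^m\ox\bigotimes_l\cO(D_l-j_lx_0)^{e_l}\cong\cO\Big\}.
$$
This is an \'etale cover of $\prod_l\Sym^{j_l}X$ of degree $m^{2g}$. Since
$(\Jac\,X)(\Bbbk)$ is divisible, it is isomorphic to the fibre of
$J_m\prod_lS_{j_l,e_l}$ over any $\Bbbk$-point. Let $T_n$ be the $A$-module
generated by the classes $[Y(m;\mathbf j,\mathbf e)]$ with $m\mid n$. It
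contains $A$.

\begin{theorem}\label{thm:subgroup}
If $\gcd(n,d)=1$, then $[\cF(n,d)]\in A$ and $[\check\cF(n,d)]\in T_n$.
\end{theorem}

\begin{proof}
A fixed point has the form $V=\bigoplus_{j=0}^rV_j$, with all $V_j\neq0$ and
$\Phi(V_{j-1})\subset V_j\ox K$. Put $E_j=V_j\ox K^j$. This identifies
$\cF(n,d)$ with a finite disjoint union of coarse moduli spaces $M(v)$ of
objects of type $v$ in $\cA_a$, where $a_j=-j(2g-2)-d/n$ (see \cite{GHS}). By
coprimality, $\theta_a(u)\neq0$ for $0<\rk u<n$. So we can replace $a$ by a
nearby admissible parameter without changing $M(v)$, and all objects of type
$v$ are simple in $\cA_a$.

Every non-zero section generates a simple object. So, for $q$ large, the
fibres of $\Fr_a(W_{i,q},v)\to M(v)$ are Severi--Brauer varieties of dimension
$N_{i,q}-1$, where $N_{i,q}=d_i+n_i(q+1-g)$. A common divisor of all these
numbers divides every $n_i$ and $d_i$. It then divides $n$ and $d$, so it is
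$1$. At a point of $M(v)$, all these varieties have the same Brauer class,
namely that of the gerbe of scalar automorphisms. This class is killed by
every $N_{i,q}$, so it is trivial. By Proposition \ref{prop:general},
$$
[\PP^{N_{i,q}-1}]\,[M(v)]=[\Fr_a(W_{i,q},v)]\in R_n.
$$
Now (3) of Section \ref{sec:rings} gives $[M(v)]\in R_n$.

Forgetting the map to $\Jac\,X$ sends $R$ to $A$. The part of $\check\cF(n,d)$
lying in $M(v)$ is the fibre of $M(v)$ over a $\Bbbk$-point of $\Jac\,X$, and
taking such a fibre sends $R_n$ to $T_n$.
\end{proof}

\section{Monodromy of the generic curve}\label{sec:monodromy}

Let $B$ be a connected fine moduli space of pointed complex curves of genus
$g$ with a level structure. In this section $\Bbbk$ is an algebraic closure of
$\CC(B)$, and $(X,x_0)$ is the geometric generic curve.

A variety $Y$ over $\Bbbk$ spreads out to a family
$\pi\colon\mathcal Y\to B'$, with $B'$ connected and \'etale over $B$. After
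shrinking $B'$, the sheaves $R^i\pi_!\CC$ and the steps of their weight
filtrations \cite{De} are local systems. Let $\cL$ be the direct limit of the
Grothendieck rings of local systems on these $B'$. Then
$$
P(Y)=\sum_{i,w}(-1)^i\,[\mathrm{Gr}^W_wR^i\pi_!\CC]\,t^w
$$
defines a ring homomorphism $P\colon K_0(\Var_\Bbbk)\to\cL[t]$.

Let $\Sigma$ be the underlying surface of a curve of the family. For a
character $\gamma\colon H_1(\Sigma,\ZZ)\to\mu_n$, put
$V_\gamma=H^1(\Sigma,\gamma)$. These spaces form local systems on a finite
\'etale cover of $B$. We have $V_{\gamma^{-1}}=V_\gamma^*$, and
$\dim V_\gamma=2g-2$ for $\gamma\neq1$. Put $G_\gamma=\Sp(V_\gamma)$ if
$\gamma^2=1$, and $G_\gamma=\SL(V_\gamma)$ otherwise. Let $G=\prod G_\gamma$,
with one factor for each set $\{\gamma,\gamma^{-1}\}$.

Apart from some cases in genus two, the next lemma is contained in the results
of Looijenga \cite{Lo}. We give a proof which covers all $g\geq2$.

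\begin{lemma}\label{lem:big}
For every $B'$ on which the $V_\gamma$ are defined, the Zariski closure of the
monodromy group of $\bigoplus V_\gamma$ contains $G$.
\end{lemma}

\begin{proof}
The image of $\pi_1(B')$ has finite index in the mapping class group, so it
contains a power of every Dehn twist. Identify $V_\gamma$ with twisted
homology, which carries a skew-Hermitian intersection form. For $l$
sufficiently divisible, the $l$-th power of the twist along a simple closed
curve $c$ acts as $\exp(lN_c)$. Here $N_c=0$ on $V_\gamma$ if
$\gamma(c)\neq1$, and $N_c(x)=\langle x,c\rangle c$ otherwise. Let
$\mathfrak g\subset\mathrm{Lie}\,G$ be generated by the $N_c$.

The factors of $\mathrm{Lie}\,G$ are simple. By the Goursat--Ribet lemma, to
prove $\mathfrak g=\mathrm{Lie}\,G$ it is enough to check two things:
$\mathfrak g$ surjects onto each factor, and for any two factors some element
of $\mathfrak g$ vanishes on exactly one of them.

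For $\gamma\neq1$, choose a geometric symplectic basis $\alpha_l,\beta_l$ with
$\gamma(\alpha_1)=\zeta\neq1$ and with $\gamma$ trivial on the other curves.
Then $V_\gamma$ is the homology of the subsurface containing the last $g-1$
handles. The twists in this subsurface generate $\mathfrak{sp}_{2g-2}$. This
is the whole factor if $\zeta=-1$ or $g=2$. Otherwise, take a band sum $c$ of
$\alpha_2$ and $\alpha_3$ along an arc which runs once along $\alpha_1$. Its
twisted class is $\alpha_2\pm\zeta^{\pm1}\alpha_3$. This is not a multiple of
a real vector, so $N_c\notin\mathfrak{sp}_{2g-2}$. As $\mathfrak{sp}_{2g-2}$
is maximal in $\mathfrak{sl}_{2g-2}$, we again get the whole factor. For
$\gamma=1$, surjectivity is classical.

Now let $\gamma'\neq\gamma^{\pm1}$. Suppose first that the kernels differ, say
$\ker\gamma\not\subset\ker\gamma'$. If $\gamma=1$, take any simple closed
curve $c$ with $\gamma'(c)\neq1$. If $\gamma\neq1$, note that $\ker\gamma$ is
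generated by its elements with $\alpha_2$-coefficient $1$. So one of these is
the class of a simple closed curve $c$ with $\gamma'(c)\neq1$. Some class
$\alpha_1+l\beta_2$ is orthogonal to $c$, so $\gamma$ is non-trivial on
$\Sigma\setminus c$. Hence $H_0(\Sigma\setminus c,\gamma)=0$, and an arc
crossing $c$ once extends to a twisted cycle. In both cases $N_c$ is non-zero
on $V_\gamma$ and zero on $V_{\gamma'}$.

If the kernels agree, then $\gamma'=\gamma^u$ with $\zeta^u\neq\zeta^{\pm1}$.
Let $\beta$ be a simple closed curve of class $\beta_2+\alpha_1$ meeting
$\alpha_2$ once. Let $c$ bound a regular neighbourhood of $\alpha_2\cup\beta$.
It is the commutator of these curves, so its class in $V_\gamma$ is
$(1-\zeta)\alpha_2$, up to a root of unity. Thus
$N_c=|1-\zeta|^2N_{\alpha_2}$ on $V_\gamma$, while
$N_c=|1-\zeta^u|^2N_{\alpha_2}$ on $V_{\gamma'}$. The two constants differ, so
$N_c-|1-\zeta|^2N_{\alpha_2}$ is the required element.
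\end{proof}

\begin{theorem}\label{thm:injective}
The homomorphism $P$ is injective on $T_n$.
\end{theorem}

\begin{proof}
We begin by reducing the set of generators. By Lemma \ref{lem:R}(i), (iii) and
(iv), we may assume that $1\leq j_l\leq g-1$ and $0\neq e_l\in\ZZ/m$. If
$h=\gcd(m,e_1,\dots,e_s)$, then $Y(m;\mathbf j,\mathbf e)$ is a disjoint union
of $h^{2g}$ copies of $Y(m/h;\mathbf j,\mathbf e/h)$. So we may also assume
that $h=1$. The following operations do not change the class of $Y$:
\begin{itemize}
\item permuting the pairs $(j_l,e_l)$;
\item changing the sign of $e_l$ when $j_l=g-1$, by Lemma \ref{lem:R}(iv);
\item multiplying $\mathbf e$ by an integer $u$ coprime to $m$, since
$M\mapsto M^u$ is an isomorphism of the two covers.
\end{itemize}
Keep one generator in each equivalence class. We show that their images under
$P$ are linearly independent over $A$.

By Lemma \ref{lem:big}, a polynomial relation in $\cL[t]$ among the exterior
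powers of the $V_\gamma$ also holds in $\mathrm{Rep}(G)[t]$, where
$\mathrm{Rep}$ is the representation ring. The ring $\mathrm{Rep}(G_1)$ is the
polynomial ring on $\Lambda^jV_1$, $1\leq j\leq g$. Over it, $\mathrm{Rep}(G)$
is the polynomial ring on
$$
y_{j,\gamma}=[\Lambda^jV_\gamma],\qquad\gamma\neq1,\quad1\leq j\leq g-1,
$$
with the sole identification $y_{g-1,\gamma}=y_{g-1,\gamma^{-1}}$.

We have $P(\LL)=t^2$. For $j<g$, the class $P(\Sym^jX)$ is
$(-t)^j[\Lambda^jV_1]$ plus terms involving only lower exterior powers. The
same holds for $P(\Jac\,X)$ with $j=g$, because
$\Lambda^{2g-j}V_1\cong\Lambda^jV_1$. So these $g+1$ elements are
algebraically independent, and $A$ embeds in $\mathrm{Rep}(G_1)[t]$.

The cohomology of $\Sym^jX$, with coefficients in the local system induced by
$\gamma$, is the graded $j$-th symmetric power of $H^*(X,\gamma)$. Decomposing
under the covering group, we obtain
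$$
P(Y(m;\mathbf j,\mathbf e))=\sum_{\gamma^m=1}\ \prod_l p_{j_l}(\gamma^{e_l}),
\qquad
p_j(\gamma)=\begin{cases}(-t)^j\,y_{j,\gamma},&\gamma\neq1,\\
P(\Sym^jX),&\gamma=1.\end{cases}
$$

Consider a combination $\sum f_Y[Y]$ of our generators, with $f_Y\in A$ not
all zero. Choose $Y=Y(m;\mathbf j,\mathbf e)$ with $f_Y\neq0$ and $m$ maximal.
Take $\gamma$ of order exactly $m$, and look at the monomial
$\prod_ly_{j_l,\gamma^{e_l}}$. The characters occurring in it generate
$\langle\gamma\rangle$, because $h=1$.

Suppose that this monomial arises from the summand $\gamma'$ of a generator
$Y'=Y(m';\mathbf j',\mathbf e')$ with $f_{Y'}\neq0$. Then
$\langle\gamma\rangle\subset\langle\gamma'\rangle$. By maximality $m'=m$, and
$\gamma'=\gamma^u$ with $u$ coprime to $m$. Comparing the variables shows that
$Y'$ is equivalent to $Y$, so $Y'=Y$. Hence the coefficient of the monomial in
$P(\sum f_Y[Y])$ is a positive integer times $(-t)^{\sum j_l}P(f_Y)$. This is
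not zero.
\end{proof}

\section{Classes of the moduli spaces of Higgs bundles}\label{sec:higgs}

We recall some standard facts \cite{Ni,Si,HT,HT2}. They are stated for
$\SL_n$, and they hold in the same way for $\GL_n$.
\begin{enumerate}
\item[(a)] Every $\CC^*$-orbit in $\check\cM(n,d)$ has a limit at $0$, and the
symplectic form has weight one. So the Bia\l ynicki-Birula strata are Zariski
locally trivial affine bundles of rank $N=\frac12\dim\check\cM(n,d)$ over the
fixed components. The number $N$ does not depend on $d$. Thus
$$
[\check\cM(n,d)]=\LL^N[\check\cF(n,d)],
$$
and $H^i_c(\check\cM(n,d))$ is pure of weight $i$. The irreducible components
of the nilpotent cone are the closures of the opposite strata, which are also
affine bundles over the fixed components.
\item[(b)] With determinant $\cO(dx_0)$, the spaces $\check\cM(n,d)$ form a
smooth family over $B$. The fixed loci form a smooth proper family.
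\item[(c)] By non-abelian Hodge theory in families, the groups
$H^i_c(\check\cM(n,d),\QQ)$ form a local system on $B$. It is given by the
action of the mapping class group on the compactly supported cohomology of the
character variety
$$
\Big\{(A_l,B_l)\in\SL_n(\CC)^{2g}\ \Big|\
\prod_l[A_l,B_l]=e^{2\pi\sqrt{-1}\,d/n}\Big\}\Big/\mathrm{PGL}_n(\CC).
$$
\end{enumerate}

\begin{proof}[Proof of Theorems \ref{thm:main-1} and \ref{thm:main-2}]
An automorphism of the field $\CC$ carries the character variety for $d$ to
the one for $d'$. The mapping class group acts by substituting words in the
$A_l$ and $B_l$, so its action commutes with this conjugation. Hence the two
varieties have isomorphic compactly supported $\ell$-adic cohomology, as
representations of the mapping class group. By comparison with singular
cohomology, the local systems in (c) for $d$ and $d'$ have the same character,
and so the same class in $\cL$.

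Let $X$ be the generic curve of Section \ref{sec:monodromy}. By (a), we get
$$
t^{2N}P(\check\cF(n,d))=P(\check\cM(n,d))=P(\check\cM(n,d'))
=t^{2N}P(\check\cF(n,d')).
$$
Theorems \ref{thm:subgroup} and \ref{thm:injective} now give
$[\check\cF(n,d)]=[\check\cF(n,d')]$ in $K_0(\Var_\Bbbk)$. In the same way
$[\cF(n,d)]=[\cF(n,d')]$. This last class lies in $A$, so it is an integer
polynomial in $\LL$, $[\Jac\,X]$ and the $[\Sym^jX]$ with $j\leq g-1$.

By (b), and since $\LL=[\PP^1]-1$, these are polynomial identities among the
geometric generic fibres of smooth proper families over $B$. Let $b\in B(\CC)$
represent a given curve. Send local coordinates at $b$ to algebraically
independent power series without constant term. This defines a morphism
$\operatorname{Spec}\CC[[t]]\to B$ which maps the closed point to $b$ and the
generic point to the generic point of $B$. The inclusion
$\CC(B)\subset\CC((t))$ extends to an embedding of $\Bbbk$ in the field of
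Puiseux series. By (4) of Section \ref{sec:rings}, the same identities hold
for the fibres at $b$, in $K_0(\Var_\CC)$. Multiplying by the power of $\LL$
in (a) gives both theorems.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
Reduce the equality $[\check\cF(n,d)]=[\check\cF(n,d')]$ modulo $\LL$. By (5)
of Section \ref{sec:rings}, each stable birational class occurs the same
number of times among the connected components of the two fixed loci. By (a),
these correspond to the irreducible components of the nilpotent cones, and
corresponding components are stably birational. The proof for $\GL_n$ is the
same.
\end{proof}

\end{document}
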